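\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\aug}{\mathfrak{I}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\colim}{\operatorname{colim}}

\begin{document}

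\title{Higher Finiteness Properties of Abelian-by-Polycyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated group with an abelian normal subgroup $A$
such that $G/A$ is polycyclic. For every $m\geq 3$ we determine when $G$ is
of type $\F_m$, and show that this is equivalent to type $\FP_m$. The
condition is that $G$ be virtually nilpotent-by-abelian with $m$-tame
Bieri--Strebel invariant. In particular, it passes to quotients and does not
depend on the class of the extension. The result follows from a criterion for
modules of type $\FP_m$ over $\Z G$, which for metabelian groups applies to
all finitely generated modules over the abelianization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Finiteness properties and tameness}
A group is of type $\F_m$ if it has a classifying space with finite
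$m$-skeleton. A module is of type $\FP_m$ if it has a projective resolution
that is finitely generated in degrees $\leq m$, and a group $G$ is of type
$\FP_m$ if the trivial $\Z G$-module $\Z$ is. For soluble groups these
properties are closely tied to the convex geometry of characters.

Let $Q$ be a finitely generated abelian group and $M$ a finitely generated
$\Z Q$-module. For $\chi\in\Hom(Q,\R)$ put $Q_\chi=\{q:\chi(q)\geq 0\}$.
Bieri and Strebel \cite{BS} introduced the cone
\[
\Delta(M)=\{\chi\neq 0 : M \text{ is not finitely generated over } \Z Q_\chi\}.
\]
The module $M$ is \emph{$m$-tame} if no sum of at most $m$ elements of
$\Delta(M)$ vanishes, the empty sum excepted.

\begin{theorem}[\cite{BS}]
A finitely generated metabelian group $G$ is finitely presented if and only if
it is of type $\FP_2$, if and only if $G'$ is $2$-tame over $G/G'$.
\end{theorem}

The $\FP_m$-conjecture of Bieri and Groves \cite{BG82} is the analogous
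statement relating type $\FP_m$ to $m$-tameness. \AA berg proved it for groups
of finite Pr\"ufer rank \cite{Ab}. Kochloukova proved it for torsion modules
of Krull dimension one \cite{K96} (see also Bux \cite{Bux}), and Bieri and
Harlander for split extensions when $m=3$ \cite{BH}. Noskov \cite{No} and
Kochloukova \cite{K96} proved the necessity of tameness for split extensions
and for torsion modules.

\subsection{Polycyclic quotients}
Since the work of Hall \cite{Ha}, finitely generated metabelian groups have
been studied as part of the larger class of abelian-by-polycyclic groups. Here
finiteness conditions restrict the structure of the group. Robinson and
Strebel found finitely presented examples that are not virtually
nilpotent-by-abelian \cite{RS}, but such examples do not exist in the next
degree.

\begin{theorem}[Groves--Kochloukova--Rodrigues \cite{GKR}]\label{thm:GKR}
An abelian-by-polycyclic group of type $\FP_3$ has a subgroup of finite index
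whose commutator subgroup is nilpotent.
\end{theorem}

This leaves the problem of deciding which of the remaining groups are of type
$\FP_m$. We solve it.

\begin{theorem}\label{thm:classification}
Let $1\to A\to G\to H\to 1$ be exact, with $G$ finitely generated, $A$ abelian
and $H$ polycyclic. For $m\geq 3$ the following are equivalent.
\begin{enumerate}
\item $G$ is of type $\F_m$.
\item $G$ is of type $\FP_m$.
\item There are subgroups $K\lhd H_0\leq H$ such that $H_0$ has finite index,
$H_0/K$ is free abelian, $K$ acts nilpotently on $A$, and the module of
coinvariants $A_K$ is $m$-tame over $H_0/K$.
\item There is a subgroup $G_0\leq G$ of finite index such that $G_0'$ is
nilpotent and $G_0'/G_0''$ is $m$-tame over $G_0/G_0'$.
\end{enumerate}
\end{theorem}

There is no hypothesis on the rank, the torsion or the Krull dimension of $A$,
and the extension need not split.

\begin{cor}\label{cor:quotients}
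Let $G$ be as above and $m\geq 3$. Then $G$ is of type $\F_m$ if and only if
$A\rtimes H$ is. In that case every quotient of $G$ is of type $\F_m$.
\end{cor}

For general nilpotent-by-abelian groups, finiteness properties do not pass to
quotients, as Abels' example shows \cite{Abels}. So one cannot simply replace
$G_0$ by its largest metabelian quotient.

\subsection{Modules of type \texorpdfstring{$\FP_m$}{FPm}}
Kochloukova proposed extending the $\FP_m$-conjecture from the trivial module
to other modules over the abelian quotient \cite{K99}, and proved a sufficient
condition for split extensions and $m=2$ \cite{K01}. Our main technical
result, Theorem \ref{thm:main}, is a criterion for modules over
abelian-by-polycyclic groups. For metabelian groups it reads as follows.

\begin{theorem}\label{thm:modules}
Let $1\to A\to G\to Q\to 1$ be exact, with $G$ finitely generated and $A,Q$
abelian. A nonzero finitely generated $\Z Q$-module $B$ is of type $\FP_m$
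over $\Z G$ if and only if
\[
\beta+\alpha_1+\dots+\alpha_\ell\neq 0
\]
whenever $1\leq\ell\leq m$, $\beta\in\Delta(B)\cup\{0\}$ and
$\alpha_1,\dots,\alpha_\ell\in\Delta(A)$.
\end{theorem}

The special case $B=\Z$ is the statement of the $\FP_m$-conjecture. Our proof
does not assume that case, or any of the partial results above.

\subsection{On the method}
We let $G$ act on a contractible cube complex with polycyclic stabilizers, and
study a $G$-invariant height function. The complex replaces the products of
trees used by \AA berg \cite{Ab} and Bux \cite{Bux}. The passage from
descending links to finiteness properties follows Brown \cite{Br} and
Bestvina--Brady \cite{BB}.

The links are controlled by ideas from toric geometry. Filtering $A$ by
lattice polytopes amounts to extending it over a toric compactification, as in
\cite{Te}, and Lemma \ref{lem:vanishing} is a noncommutative form of a
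familiar vanishing statement for modules over the Cox ring \cite{Cox}.
Encoding such modules by coefficient systems on a periodic hyperplane
arrangement is the mechanism of the coherent-constructible correspondence
\cite{Bo,FLTZ,HHL}. Coefficients twisted by monodromy appear in that setting
in \cite{HS}. All the toric statements we need are proved below.

We do not treat finite presentability of the groups that fail to be virtually
nilpotent-by-abelian. For all other abelian-by-polycyclic groups our criterion
holds for every $m\geq 1$ (Proposition \ref{prop:nba}).

\subsection{Outline of the paper}
Section 2 collects background on finiteness properties and on the cone
$\Delta$. Section 3 constructs the cube complex and states the main theorem.
Section 4 computes the links. Section 5 passes from links to sublevel sets and
proves that tameness is sufficient. Section 6 proves that it is necessary.
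Section 7 deduces the results stated above.

\section{Notations and generalities}

\subsection{Finiteness properties}
Modules are left modules, and $\aug_\Gamma\subset\Z\Gamma$ is the augmentation
ideal of a group $\Gamma$. We say that $\Gamma$ acts \emph{nilpotently} on $M$
if $\aug_\Gamma^c M=0$ for some $c$. We use the following standard facts.
\begin{itemize}
\item[(F1)] A polycyclic group is of type $\F_\infty$, and its integral group
ring is Noetherian \cite{Ha}.
\item[(F2)] If $0\to M'\to P\to M\to 0$ is exact and $P$ is of type
$\FP_\infty$, then for $m\geq1$ the module $M$ is of type $\FP_m$ if and only
if $M'$ is of type $\FP_{m-1}$ \cite[Proposition 1.4]{Bi}.
\item[(F3)] A group acting on an $(m-1)$-connected CW complex with finitely
many orbits of cells and with cell stabilizers of type $\F_\infty$ is of type
$\F_m$ \cite{Br}.
\item[(F4)] Types $\F_m$ and $\FP_m$, for groups and for modules, are
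unchanged on passing to a subgroup of finite index.
\end{itemize}

\subsection{The Bieri--Strebel cone}
Let $M$ be a finitely generated module over a finitely generated abelian
group. By \cite[Section 2]{BS}, the cone $\Delta(M)$ is unchanged on
restricting to a subgroup of finite index, and
$\Delta(M)=\Delta(M')\cup\Delta(M/M')$ for each submodule $M'$. We also need
polyhedrality.

\begin{theorem}[Bieri--Groves \cite{BG84}]\label{thm:BG}
The set $\Delta(M)\cup\{0\}$ is a finite union of closed rational polyhedral
cones.
\end{theorem}

The following is in force until the end of Section 6.

\begin{assumption}\label{ass:setting}
The sequence $1\to A\to G\to H\to 1$ is exact, $G$ is finitely generated, $A$
is abelian and $H$ is polycyclic. The subgroup $K\lhd H$ has quotient
$Q=H/K\cong\Z^n$. We are given a nonzero finitely generated $\Z H$-module $B$,
and $K$ acts nilpotently on $A$ and on $B$.
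\end{assumption}

The module $A$ is finitely generated because $H$ is finitely presented.
Characters of $Q$ are regarded as characters of $H$ and of $G$, and $\bar h$
is the image of $h$ in $Q$. We fix an inner product on $Q_\R=Q\otimes\R$ and
use it to identify $Q_\R$ with $\Hom(Q,\R)$.

For a finitely generated $\Z H$-module $M$, let $\Delta(M)$ be the set of
nonzero $\chi\in\Hom(Q,\R)$ such that $M$ is not finitely generated over
$\Z H_\chi$, where $H_\chi=\{h:\chi(h)\geq0\}$.

\begin{lemma}\label{lem:coinvariants}
If $K$ acts nilpotently on $M$, then $\Delta(M)=\Delta(M_K)$. In particular,
Theorem \ref{thm:BG} applies to $\Delta(A)$ and $\Delta(B)$.
\end{lemma}
\begin{proof}
Finite generation passes from $M$ to $M_K$. Conversely, suppose that
$M=M'+\aug_K M$ for a finitely generated $\Z H_\chi$-submodule $M'$. As
$K\subset H_\chi$, iteration gives $M=M'+\aug_K^cM=M'$.
\end{proof}

\begin{lemma}\label{lem:push}
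Let $v_1,\dots,v_b$ generate $M$, and let $0\neq\chi\notin\Delta(M)$. Then
there are relations
\begin{equation}\label{eq:push}
v_j=\sum_k\rho_{jk}v_k,\qquad \rho_{jk}\in\Z H,
\end{equation}
such that $\chi$ is strictly positive on the support of each $\rho_{jk}$.
\end{lemma}
\begin{proof}
For some constant $C$, the group $M$ is spanned by the elements $hv_k$ with
$\chi(h)\geq -C$. Choose $h_0$ with $\chi(h_0)>C$ and use $M=h_0M$.
\end{proof}

\begin{definition}\label{def:tame}
A \emph{relation of length $\ell\geq 1$} is an identity
\[
\alpha_1+\dots+\alpha_\ell=0
\qquad\text{or}\qquad
\alpha_1+\dots+\alpha_\ell+\beta=0
\]
with $\alpha_j\in\Delta(A)$ and $\beta\in\Delta(B)$. The pair $(A,B)$ is
\emph{$m$-tame} if there is no relation of length at most $m$. Every pair is
$0$-tame.
\end{definition}

If $n=0$, then $A$ is a finitely generated abelian group, $G$ is polycyclic,
and there are no relations. Theorem \ref{thm:main} below then follows from
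(F1), so we assume $n\geq 1$.

\section{The cube complex of an extension}

\subsection{Good filtrations}
Let $0<\epsilon\leq\pi/12$. Choose distinct surjective homomorphisms
$\chi_1,\dots,\chi_r\colon Q\to\Z$ that are \emph{$\epsilon$-dense}: each
nonzero vector of $Q_\R$ makes an angle at most $\epsilon$ with some $\chi_i$.
From now on $\chi=(\chi_1,\dots,\chi_r)\colon Q\to\Z^r$. We order $\Z^r$
coordinatewise, write $e_i$ for its basis vectors, and put
$e_J=\sum_{i\in J}e_i$. For $d\in\Z^r$ let
\[
H_d=\{h\in H:\chi(h)\geq -d\}.
\]
This is a finite union of cosets of $K$, since the $\chi_i$ positively span
$Q_\R$.

\begin{definition}
A \emph{good filtration} of a $\Z H$-module $M$ is a family of subgroups
\[
M_d=\sum_j\ \sum_{h\in H_{d-d^j}}\Z\, hv_j\qquad(d\in\Z^r),
\]
given by finitely many pairs $(v_j,d^j)\in M\times\Z^r$ such that the $v_j$
generate $M$.
\end{definition}

A good filtration satisfies
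\begin{equation}\label{eq:filtration}
M_d\subset M_{d'}\ \text{ for } d\leq d',\qquad
hM_d=M_{d-\chi(h)},\qquad \bigcup_d M_d=M.
\end{equation}
Let $S=\Z H[x_1,\dots,x_r]$, with central variables, graded by $\deg x_i=e_i$
and $\deg h=-\chi(h)$. It is Noetherian by (F1) and the Hilbert basis theorem.
Any family satisfying \eqref{eq:filtration} defines a graded $S$-module
$\widehat M=\bigoplus_d M_d$, on which $x_i$ acts by the inclusion
$M_d\subset M_{d+e_i}$. The family is a good filtration exactly when
$\widehat M$ is finitely generated.

\begin{lemma}\label{lem:good}
A good filtration of $M$ induces a good filtration on each submodule. If $K$
acts nilpotently on $M$, each $M_d$ is a finitely generated abelian group.
\end{lemma}
\begin{proof}
The first claim holds because $S$ is Noetherian. For the second, $M_d$ is a
finitely generated module over some $\Z K/\aug_K^c$, and this ring is
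additively finitely generated because $K$ is finitely generated.
\end{proof}

\subsection{The torsors \texorpdfstring{$X_d$}{Xd}}
Put $\At=\aug_G/\aug_A\aug_G$, a finitely generated $\Z H$-module, and let
$D(g)\in\At$ be the class of $g-1$. Then $D(gg')=D(g)+gD(g')$, and there is
the standard exact sequence of $\Z H$-modules
\[
0\longrightarrow A\xrightarrow{\ D\ }\At\xrightarrow{\ \pi\ }\aug_H
\longrightarrow 0 .
\]
We regard $A$ as a submodule of $\At$. The groups $\Z H_d$ form a good
filtration of $\Z H$, which induces one on $\aug_H$. Lift its defining pairs
to $\At$ and adjoin generators of $\At$ in degree $0$. This gives a good
filtration with
\begin{equation}\label{eq:lift}
\pi(\At_d)\supset\aug_H\cap\Z H_d .
\end{equation}
Put $A_d=A\cap\At_d$, and fix any good filtration $B_d$ of $B$.

Let $\Dc=\{d:H_d\neq\emptyset\}$, a directed poset. For $d\in\Dc$ define
\[
X_d=\{D(g)+\At_d : g\in G \text{ maps into } H_d\}\subset \At/\At_d .
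\]
There are natural maps $X_d\to X_{d'}$ for $d\leq d'$. An element
$\gamma\in G$ induces compatible bijections
\[
X_d\to X_{d-\chi(\gamma)},\qquad
D(g)+\At_d\longmapsto D(\gamma g)+\At_{d-\chi(\gamma)} .
\]
In particular, $A$ acts on $X_d$ by translation.

\begin{lemma}\label{lem:torsor}
The set $X_d$ is a torsor under $A/A_d$.
\end{lemma}
\begin{proof}
If $g,g'$ map into $H_d$, then $\pi(D(g)-D(g'))\in\aug_H\cap\Z H_d$. By
\eqref{eq:lift}, $D(g)-D(g')\in A+\At_d$. So $A$ acts transitively, with
stabilizer $A\cap\At_d$.
\end{proof}

\subsection{The arrangement and its dual}
On $E=Q_\R\times\R$, with coordinates $(c,t)$, consider the affine functions
\[
y_i(c,t)=t\,|\chi_i|-\chi_i(c)+\eta_i .
\]
The hyperplanes $\{y_i=k\}$, $k\in\Z$, are called \emph{walls}. Choosing
$\eta\in\R^r$ outside a countable union of hyperplanes, we arrange that walls
with a common point have linearly independent normals. The arrangement is
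locally finite and invariant under translation of $c$ by $Q$. Its
\emph{faces} are the maximal sets on which $\lfloor y\rfloor$ and
$\lceil y\rceil$ are constant. They are relatively open convex polytopes, and
they are bounded because the $dy_i$ span $E^*$.

The face $F$ containing a point $p$ has the \emph{dual cube}
\[
\square_F=\prod_{i=1}^r\bigl[\lceil y_i(p)\rceil-1,\ \lfloor y_i(p)\rfloor\bigr]
\subset\R^r ,
\]
of dimension $\operatorname{codim}F\leq n+1$. Write $d(F)$ for its lowest
corner. The faces of $\square_F$ are the cubes $\square_{F'}$ with
$F\subset\overline{F'}$, and for these $d(F')\geq d(F)$.

For a nonempty convex open set $U\subset E$, the cubes dual to the faces that
meet $U$ form a complex $\Cc(U)$. It is the dual cell complex of the
arrangement in $U$, so it is homotopy equivalent to $U$ and hence
contractible. Put $\Cc=\Cc(\{t>t_0\})$, where $t_0$ is large.

Each vertex $d$ of $\Cc$ satisfies $|d_i-y_i(c,t)|\leq1$ for some $(c,t)$ with
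$t>t_0$. Therefore
\begin{equation}\label{eq:estimate}
d_i+\chi_i(h)=t\,|\chi_i|-\chi_i(c-\bar h)+O(1)\qquad(h\in H),
\end{equation}
with a constant independent of $d,c,t,h$. Taking $\bar h$ near $c$, we see
that all vertices of $\Cc$ lie in $\Dc$ once $t_0$ is large.

\begin{construction}
Let $\Xc$ be the regular cell complex with one cell $(F,\xi)$ for each face
$F$ meeting $\{t>t_0\}$ and each $\xi\in X_{d(F)}$. The cell is a copy of
$\square_F$, and its face over $\square_{F'}$ is labelled by the image of
$\xi$ in $X_{d(F')}$. Let $C$ be the chain complex
\[
C_j=\bigoplus_{\operatorname{codim}F=j}\Z[X_{d(F)}]\otimes B_{d(F)},
\]
whose differential is the cubical boundary combined with the inclusions
$B_{d(F)}\subset B_{d(F')}$. It has the augmentation $C_0\to B$,
$\xi\otimes b\mapsto b$. An element $\gamma\in G$ acts on $\Xc$ and $C$ by
translating $F$ by $\bar\gamma$ and acting on $\xi$ and $b$.

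For $t_0<s\leq\infty$, let $\Xc^s\subset\Xc$ and $C^s\subset C$ be the
$G$-subcomplexes given by the faces that meet $\{t_0<t<s\}$.
\end{construction}

\begin{lemma}\label{lem:finite}
For $s<\infty$ the complex $\Xc^s$ has finitely many orbits of cells, with
polycyclic stabilizers, and each $C^s_j$ is of type $\FP_\infty$ over $\Z G$.
\end{lemma}
\begin{proof}
Only finitely many $Q$-orbits of faces meet the slab, and $A$ is transitive on
each $X_d$. The stabilizer $\Gamma$ of $(F,\xi)$ meets $A$ in the finitely
generated group $A_{d(F)}$, so it is polycyclic. The orbit of the cell
contributes $\Z G\otimes_{\Z\Gamma}B_{d(F)}$ to $C$, and this is of type
$\FP_\infty$ by Lemma \ref{lem:good} and (F1).
\end{proof}

\begin{prop}\label{prop:resolution}
The complex $\Xc$ is contractible, and $C\to B$ is a resolution.
\end{prop}
\begin{proof}
For $a\in\Dc$, the cubes of $\Cc$ with lowest corner $\geq a$ form the complex
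$\Cc(U_a)$, where
\[
U_a=\{t>t_0,\ y_i>a_i\text{ for all }i\}.
\]
This set is nonempty, convex and open, so $\Cc(U_a)$ is contractible.

Order the pairs $(a,\xi)$ with $\xi\in X_a$ by declaring
$(a,\xi)\leq(a',\xi')$ if $a\leq a'$ and $\xi\mapsto\xi'$. This poset is
directed, because the $\At_d$ exhaust $\At$, so it is contractible. The poset
of cells of $\Xc$, ordered by reverse inclusion, maps to it by
$(F,\xi)\mapsto(d(F),\xi)$. The preimage of the elements $\geq(a,\xi)$ is
isomorphic to the poset of cells of $\Cc(U_a)$. By Quillen's fibre lemma
\cite[Proposition 1.6]{Qu}, $\Xc$ is contractible.

For a functor $\Fc$ from $\Dc$ to abelian groups, form the cubical chain
complex $C(\Fc)=\bigoplus_F\Fc(d(F))$, augmented to $\colim\Fc$. This
construction is exact in $\Fc$ and commutes with direct sums. If
$\Fc=\Z[\Hom_\Dc(a,-)]$, it is the augmented chain complex of $\Cc(U_a)$,
which is exact. Resolve a general $\Fc$ by sums of such functors. Since
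directed colimits are exact, we find that $C(\Fc)$ resolves $\colim\Fc$. For
$\Fc(d)=\Z[X_d]\otimes B_d$ the colimit is $B$.
\end{proof}

\subsection{Main theorem}
The next three sections prove the following.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:setting}, let $m\geq1$.
\begin{enumerate}
\item The module $B$ is of type $\FP_m$ over $\Z G$ if and only if $(A,B)$ is
$m$-tame.
\item The group $G$ is of type $\F_m$ if and only if it is of type $\FP_m$, if
and only if $A_K$ is $m$-tame over $Q$.
\end{enumerate}
\end{theorem}

\section{Local case}

In this section and the next, $(A,B)$ is $m$-tame for some $m\geq0$.

\subsection{Choice of constants}

\begin{lemma}\label{lem:delta}
There is $0<\delta\leq\pi/4$ with the following property. Let
$\psi_1+\dots+\psi_k=0$, with $k\geq1$ and all $\psi_a\neq0$.
\begin{enumerate}
\item If every $\psi_a$ is within angle $2\delta$ of $\Delta(A)$, then
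$k\geq m+1$.
\item If one $\psi_a$ is within angle $2\delta$ of $\Delta(B)$ and the others
are within angle $2\delta$ of $\Delta(A)$, then $k\geq m+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Otherwise take counterexamples with $\delta\to0$, normalized by
$\max_a|\psi_a|=1$, and pass to a convergent subsequence. At least two of the
limits are nonzero. Since the cones are closed away from the origin, the
nonzero limits form a relation of length at most $m$.
\end{proof}

Fix such a $\delta$, and fix finite generating sets of $A$ and $B$. For
$M\in\{A,B\}$, call a nonzero character \emph{$M$-far} if it makes an angle at
least $\delta$ with every element of $\Delta(M)$. The $M$-far unit vectors
form a compact set, and the positivity in Lemma \ref{lem:push} is an open
condition. So we can choose $\epsilon>0$ such that
\begin{itemize}
\item[(E1)] $3n\epsilon\leq\delta$;
\item[(E2)] for $M\in\{A,B\}$ and each $M$-far character $\psi$, there is a
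system \eqref{eq:push} on whose supports all characters within angle
$3\epsilon$ of $\psi$ are positive.
\end{itemize}
We perform the constructions of Section 3 with any $\epsilon$-dense family
$\chi_1,\dots,\chi_r$. The number $t_0$ will be increased finitely many times.

\subsection{A vanishing lemma}
Call $\sigma\subset\{1,\dots,r\}$ \emph{small} if the $\chi_i$, $i\in\sigma$,
make pairwise angles at most $3\epsilon$. Write $x_J=\prod_{i\in J}x_i$, and
let $\sigma^c$ be the complement of $\sigma$.

\begin{lemma}\label{lem:vanishing}
Let $W$ be a finitely generated graded $S$-module on which $x_{\sigma^c}$ acts
nilpotently for every small $\sigma$. If $t_0$ is large, then $W_d=0$ for
every vertex $d$ of $\Cc$.
\end{lemma}
\begin{proof}
Choose $\kappa$ with $x_{\sigma^c}^\kappa W=0$ for all small $\sigma$, and
choose homogeneous generators $w_j$ of degrees $d^j$. The group $W_d$ is
spanned by the elements $hx^aw_j$ with $a=d-d^j+\chi(h)\geq0$. It suffices to
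show that $\sigma=\{i:a_i<\kappa\}$ is small, and we may assume that it is
nonempty.

Put $u_i=\chi_i/|\chi_i|$ and $z=(c-\bar h)/t$, with $(c,t)$ as in
\eqref{eq:estimate}. Then
\[
a_i=t\,|\chi_i|\,(1-u_i(z))+O(1).
\]
Hence $u_i(z)\leq1+O(1/t)$ for all $i$. By $\epsilon$-density,
$|z|\cos\epsilon\leq1+O(1/t)$. For $i\in\sigma$ we also have
$u_i(z)\geq1-O(1/t)$. When $t_0$ is large, it follows that $z\neq0$ and
\[
\cos\angle(u_i,z)\geq(1-O(1/t))\cos\epsilon>\cos(3\epsilon/2)
\qquad(i\in\sigma).
\]
So $\sigma$ is small.
\end{proof}

\begin{prop}\label{prop:CRT}
If $t_0$ is large, the following hold for $M\in\{A,B\}$ and every vertex $d$
of $\Cc$.
\begin{enumerate}
\item Suppose that $\angle(\chi_i,\chi_j)>3\epsilon$ for all $i\in J$ and
$j\in J'$. Then
\[
M_d/M_{d-e_J-e_{J'}}\xrightarrow{\ \sim\ }
M_d/M_{d-e_J}\oplus M_d/M_{d-e_{J'}} .
\]
\item If $\chi_i$ is $M$-far, then $M_{d-e_i}=M_d$.
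\end{enumerate}
\end{prop}
\begin{proof}
(1) The Koszul homology of $(x_J,x_{J'})$ on $\widehat M$ is finitely
generated over $S$ and is killed by $x_J$ and $x_{J'}$. A small set $\sigma$
is disjoint from $J$ or from $J'$, so one of these two monomials divides
$x_{\sigma^c}$. By Lemma \ref{lem:vanishing}, the sequence
\[
0\to M_{d-e_J-e_{J'}}\to M_{d-e_J}\oplus M_{d-e_{J'}}\to M_d\to0
\]
is exact. This is the claim.

(2) We apply Lemma \ref{lem:vanishing} to $W=\widehat M/x_i\widehat M$. Let
$\sigma$ be small. If $i\notin\sigma$, then $x_{\sigma^c}W=0$. If
$i\in\sigma$, then (E2) gives a system \eqref{eq:push} with $\chi_j\geq1$ on
its supports for all $j\in\sigma$.

Let $v\in M_f$, where $f\in\Z^r$. Write $v$ in terms of the fixed generators
and substitute \eqref{eq:push} repeatedly. By \eqref{eq:filtration}, we obtain
$v\in M_{f'}$ for some $f'$ with $f'_j<f_j$ for all $j\in\sigma$. For large
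$\kappa$ we have $f'\leq f+\kappa e_{\sigma^c}-e_i$, so
$x_{\sigma^c}^\kappa$ kills the class of $v$ in $W_f$. As $W$ is finitely
generated and the variables are central, $x_{\sigma^c}$ acts nilpotently.
\end{proof}

We now fix $t_0$ so that Proposition \ref{prop:CRT} holds.

\subsection{Links}
Let $[d-e_I,d]$ be a cube of $\Cc$, and let $\xi\in X_d$. For $J\subset I$,
let $Y_J$ be the fibre of $X_{d-e_J}\to X_d$ over $\xi$. It is a torsor under
$A_d/A_{d-e_J}$.

Let $L=L(d,I,\xi)$ be the cell complex with one simplex of dimension $|J|-1$
for each nonempty $J\subset I$ and each element of $Y_J$. Its face maps are
the maps $Y_J\to Y_{J\setminus\{i\}}$. Let $T=T(d,I,\xi)$ be the chain complex
\[
T_j=\bigoplus_{J\subset I,\ |J|=j}\Z[Y_J]\otimes B_{d-e_J},
\]
whose differential is the alternating sum of the face maps.

\begin{prop}\label{prop:link}
Suppose that $I\neq\emptyset$ and $\sum_{i\in I}\lambda_i\chi_i=0$ with all
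$\lambda_i>0$. Then $L$ is $(m-1)$-connected, and $H_j(T)=0$ for $j\leq m$.
\end{prop}
\begin{proof}
Join $i,j\in I$ by an edge if $\angle(\chi_i,\chi_j)\leq3\epsilon$, and let
$I_1,\dots,I_k$ be the components of this graph. As $|I|\leq n+1$, each
component has angular diameter at most $\delta$, by (E1). Therefore
$\psi_a=\sum_{i\in I_a}\lambda_i\chi_i$ is nonzero and lies within angle
$\delta$ of each $\chi_i$, $i\in I_a$. Also $\sum_a\psi_a=0$.

Call $I_a$ \emph{$M$-active} if some $\chi_i$ with $i\in I_a$ is not $M$-far.
In that case $\psi_a$ is within angle $2\delta$ of $\Delta(M)$. By Proposition
\ref{prop:CRT}(1) and induction,
\begin{equation}\label{eq:CRT}
M_d/M_{d-e_J}\cong\bigoplus_{a=1}^k M_d/M_{d-e_{J\cap I_a}}
\qquad(J\subset I,\ M\in\{A,B\}).
\end{equation}
By Proposition \ref{prop:CRT}(2), the $a$-th summand vanishes unless $I_a$ is
$M$-active.

For $M=A$ this shows that the map of torsors $Y_J\to\prod_aY_{J\cap I_a}$ is
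bijective. So $L$ is the join of the nonempty complexes $L_a=L(d,I_a,\xi)$. If
some $I_a$ is not $A$-active, then $L_a$ is a simplex and $L$ is contractible.
Otherwise $k\geq m+1$ by Lemma \ref{lem:delta}(1), and a join of $k$ nonempty
complexes is $(k-2)$-connected. This proves the first claim.

For the second, define complexes graded by $|J|$,
\[
P_a=\bigoplus_{J\subset I_a}\Z[Y_J],\qquad
P'_a=\bigoplus_{J\subset I_a}\Z[Y_J]\otimes\bigl(B_d/B_{d-e_J}\bigr).
\]
The complex $P_a$ is the augmented chain complex of $L_a$, shifted up by one.
It is chain homotopy equivalent to a complex in degrees $\geq1$, and is
contractible unless $I_a$ is $A$-active. The complex $P'_a$ lies in degrees
$\geq1$, and is zero unless $I_a$ is $B$-active. From \eqref{eq:CRT} for $M=B$
we get an exact sequence
\[
0\to T\to P_1\otimes\dots\otimes P_k\otimes B_d\to
\bigoplus_{a=1}^k P_1\otimes\dots\otimes P'_a\otimes\dots\otimes P_k\to0 .
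\]
The homology of the last two terms lies in degrees $\geq k$. The middle term
is acyclic unless all components are $A$-active, in which case $k\geq m+1$.
The $a$-th summand on the right is acyclic unless $I_a$ is $B$-active and all
other components are $A$-active, in which case $k\geq m+2$ by Lemma
\ref{lem:delta}(2). The long exact sequence gives $H_j(T)=0$ for $j\leq m$.
\end{proof}

\section{Descent}

We next assemble the local statements along the function $t$. Cells are added
only at a discrete set of heights, and at each height they come in blocks
described by the links of Section 4.

\begin{prop}\label{prop:descent}
For $t_0<s<s'\leq\infty$, the pair $(\Xc^{s'},\Xc^s)$ is $m$-connected, and
$H_j(C^{s'}/C^s)=0$ for $j\leq m$.
\end{prop}
\begin{proof}
A bounded interval contains only finitely many heights of vertices of the
arrangement, by $Q$-invariance. It therefore suffices to treat the case in
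which the new cells lie over the faces $F$ with $\inf_Ft=s$.

For such a face, $\overline F\cap\{t=s\}$ is the closure of a face $F_0$,
which we call the \emph{bottom} of $F$. If $\square_{F'}\subset\square_F$,
then either $F'$ meets $\{t<s\}$, or the closure of its bottom contains $F_0$.
So we may attach the new cells in order of decreasing dimension of their
bottoms. Cells with distinct bottoms of equal dimension are attached
independently.

Fix a bottom $F_0$. Let $d$ be the value of $\lfloor y\rfloor$ on $F_0$, and
let $\{y_i=d_i\}$, $i\in I$, be the walls containing it. Since $t$ is constant
on $F_0$,
\begin{equation}\label{eq:multipliers}
t-s=\sum_{i\in I}\lambda_i(y_i-d_i)
\end{equation}
for unique real numbers $\lambda_i$. Partition $I=I_+\sqcup I_-\sqcup I_0$ by
the sign of $\lambda_i$.

The faces with bottom $F_0$ are the faces adjacent to $F_0$ on which, for each
$i\in I$, the function $y_i-d_i$ is zero or has the sign of $\lambda_i$. The
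$i$-th factor of the dual cube of such a face is
\[
\begin{cases}
[d_i-1,d_i]\ \text{ or }\ \{d_i\}, & i\in I_+,\\
[d_i-1,d_i]\ \text{ or }\ \{d_i-1\}, & i\in I_-,\\
[d_i-1,d_i], & i\in I_0,\\
\{d_i\}, & i\notin I.
\end{cases}
\]
Put $d'=d-e_{I_-\cup I_0}$. The lowest corner of this cube is $d'-e_J$, where
$J\subset I_+$ is the set of indices in $I_+$ with an interval factor. Group
the cells over these cubes according to the image $\xi\in X_{d'}$ of their
label. Each group consists of the relative cells of the pair
\begin{equation}\label{eq:block}
(\operatorname{Cone}L,L)\times([0,1],\{1\})^{I_-}\times([0,1],\{0,1\})^{I_0},
\qquad L=L(d',I_+,\xi),
\end{equation}
attached along the second member of the pair. Here the cone over a simplex of
type $J$ is identified with the cube $[d'-e_J,d']$, with apex $d'$. The
contribution of the group to the relative chain complex is
\begin{equation}\label{eq:blockchain}
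T(d',I_+,\xi)\otimes(\Z\xrightarrow{\,1\,}\Z)^{\otimes I_-},
\end{equation}
shifted up by $|I_0|$.

If $I_-\neq\emptyset$, both members of \eqref{eq:block} are contractible and
\eqref{eq:blockchain} is acyclic. If $I_-=\emptyset$, then
\eqref{eq:multipliers} shows that $I_+\neq\emptyset$ and
$\sum_{i\in I_+}\lambda_i\chi_i=0$, so Proposition \ref{prop:link} applies.
The second member of \eqref{eq:block} is then homotopy equivalent to the
$|I_0|$-fold suspension of $L$, and so is $(m-1)$-connected. In both cases the
pair \eqref{eq:block} is $m$-connected, and \eqref{eq:blockchain} has no
homology in degrees $\leq m$.
\end{proof}

\begin{cor}\label{cor:sufficient}
For $s>t_0$ the sequence
\[
C^s_m\to\dots\to C^s_0\to B\to0
\]
is exact. The module $B$ is of type $\FP_m$ over $\Z G$, and $G$ is of type
$\F_m$.
\end{cor}
\begin{proof}
Take $s'=\infty$ and use Proposition \ref{prop:resolution}. This gives the
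exactness, and shows that $\Xc^s$ is $(m-1)$-connected. For finite $s$, apply
Lemma \ref{lem:finite} together with (F2) and (F3).
\end{proof}

\section{The non-tame case}

Let $\ell\geq1$ be the least length of a relation, so that $(A,B)$ is
$(\ell-1)$-tame. We prove that $B$ is not of type $\FP_\ell$.

\subsection{Adapting the arrangement}
By Theorem \ref{thm:BG}, the terms of a relation lie in rational polyhedral
cones contained in $\Delta(A)\cup\{0\}$ and $\Delta(B)\cup\{0\}$. Rational
points are dense among the tuples in these cones with sum zero. Hence there is
a rational relation of length $\ell$. Choose one with the fewest terms, and
rescale it to the form
\[
\sum_{i\in R}\mu_i\chi_i=0,\qquad \mu_i>0,\qquad
\sum_{i\in R}\mu_i|\chi_i|=1,
\]
where each $\chi_i\colon Q\to\Z$ is surjective. Put $R'=\{1,\dots,\ell\}$. We
number the terms so that $\chi_i\in\Delta(A)$ for $i\in R'$ and one of the
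following holds:
\begin{itemize}
\item[(i)] $R=R'$;
\item[(ii)] $R=R'\cup\{\ell+1\}$ and $\chi_{\ell+1}\in\Delta(B)$.
\end{itemize}

The vectors $(-\chi_i,|\chi_i|)$, $i\in R$, are linearly independent.
Otherwise we could add a multiple of a dependence to $(\mu_i)$ until a
coefficient vanishes. This would give a rational relation of length at most
$\ell$ with fewer terms. In particular, the $\chi_i$ are distinct.

Choose $\delta$ and $\epsilon$ as in Section 4 with $m=\ell-1$, and extend
these characters to an $\epsilon$-dense family. Then
\begin{equation}\label{eq:height}
t=\sum_{i\in R}\mu_i(y_i-\eta_i).
\end{equation}
We write $\widetilde H$ for the homology of a complex augmented to $B$.

\begin{lemma}\label{lem:dies}
If $B$ is of type $\FP_\ell$, then $\widetilde H_{\ell-1}(C^s)=0$ for all
large $s$.
\end{lemma}
\begin{proof}
Fix $t_0<s_1<\infty$. By Corollary \ref{cor:sufficient} there is an exact
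sequence
\[
0\to Z\to C^{s_1}_{\ell-1}\to\dots\to C^{s_1}_0\to B\to0 .
\]
By (F2) the module of cycles $Z$ is finitely generated. Its generators bound
in $C$, hence in $C^s$ for large $s$. So the map
$\widetilde H_{\ell-1}(C^{s_1})\to\widetilde H_{\ell-1}(C^s)$ is zero. It is
also surjective, by Proposition \ref{prop:descent}.
\end{proof}

\subsection{An essential cycle}
Choose large integers $d_i$, $i\in R$. The walls $\{y_i=d_i\}$, $i\in R$, meet
in a nonempty affine subspace. By \eqref{eq:height}, $t$ takes a constant
value $s$ on it, and $s$ can be made arbitrarily large. No other wall contains
this subspace, by the choice of $\eta$. So it has a point $p=(c,s)$ on no
other wall. Put $d=\lfloor y(p)\rfloor$. Then $[d-e_R,d]$ is a cube of $\Cc$.

For a good filtration of $M$, let $M^i_k$ be the union of the subgroups $M_f$
with $f_i=k$.

\begin{lemma}\label{lem:elements}
Let $M\in\{A,B\}$, and let $i\in R$ with $\chi_i\in\Delta(M)$. If $s$ is
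large, then $M_{d-e_{R\setminus\{i\}}}$ is not contained in $M^i_{d_i-1}$.
\end{lemma}
\begin{proof}
The group $M^i_k$ is spanned by the $hv_j$ with $\chi_i(h)\geq d^j_i-k$, so it
is finitely generated over $\Z H_{\chi_i}$. These groups exhaust $M$, and
$hM^i_k=M^i_{k-\chi_i(h)}$. If $M^i_{-1}=M^i_0$, they would all equal $M$,
contradicting $\chi_i\in\Delta(M)$. So we can fix $f$ with $f_i=0$ and
$v\in M_f\setminus M^i_{-1}$.

We have $\chi_i(c-s\chi_i/|\chi_i|)=\eta_i-d_i$. As $\chi_i$ is surjective,
there is $h\in H$ with $\chi_i(h)=-d_i$ such that $\bar h$ is within a
uniformly bounded distance of $c-s\chi_i/|\chi_i|$. For $j\neq i$,
\eqref{eq:estimate} gives
\[
d_j+\chi_j(h)=s\,|\chi_j|\bigl(1-\cos\angle(\chi_i,\chi_j)\bigr)+O(1),
\]
which exceeds $f_j$ for large $s$. Hence
$f-\chi(h)\leq d-e_{R\setminus\{i\}}$. The element $hv$ lies in
$M_{d-e_{R\setminus\{i\}}}$ but not in $M^i_{d_i-1}$.
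\end{proof}

\begin{prop}\label{prop:essential}
If $s$ is large and chosen as above, then $\widetilde H_{\ell-1}(C^s)\neq0$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:elements}, choose
\[
a_i\in A_{d-e_{R\setminus\{i\}}}\setminus A^i_{d_i-1}\qquad(i\in R').
\]
Put $\overline B=B$ in case (i), and $\overline B=B/B^{\ell+1}_{d_{\ell+1}-1}$
in case (ii). There is $b\in B_{d-e_{R'}}$ with nonzero image
$\bar b\in\overline B$. In case (ii) this is Lemma \ref{lem:elements}. In case
(i), translate a fixed nonzero element of $B$ by some $h$ with $\bar h$ near
$c$, and use \eqref{eq:estimate}.

Let $\square=[d-e_{R'},d]$, choose $\xi\in X_{d-e_{R'}}$, and define
\[
z=\sum_{J\subset R'}(-1)^{|J|}\Bigl(\square,\ \xi+\sum_{i\in J}a_i\Bigr)
\otimes b\ \in C_\ell .
\]
The upper face of $\square$ in direction $i$ has lowest corner
$d-e_{R'\setminus\{i\}}$, and $a_i$ acts trivially on the corresponding
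torsor. So the terms of $\partial z$ over this face cancel in pairs.

The lower face in direction $i$ is dual to the face adjacent to $p$ on which
$y_i<d_i$, $y_j=d_j$ for $j\in R'\setminus\{i\}$, and, in case (ii),
$y_{\ell+1}>d_{\ell+1}$. By \eqref{eq:height} this face meets $\{t_0<t<s\}$.
Hence $\partial z$ is a cycle in the augmented complex $C^s$.

To show that it does not bound there, we define a homomorphism
\[
\phi\colon C_\ell\to
\Bigl(\bigotimes_{i\in R'}\Z\bigl[\At/\At^i_{d_i-1}\bigr]\Bigr)\otimes\overline B .
\]
Consider a generator $(\square',\xi')\otimes b'$. If the $i$-th factor of
$\square'$ is $[d_i-1,d_i]$ for every $i\in R'$, then $\xi'$ has an image
$\xi'_i\in\At/\At^i_{d_i-1}$ for each such $i$, and we set
\[
\phi\bigl((\square',\xi')\otimes b'\bigr)
=[\xi'_1]\otimes\dots\otimes[\xi'_\ell]\otimes\bar b' .
\]
On all other generators $\phi$ is zero. It has three properties.

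First, $\phi\circ\partial=0$. An $(\ell+1)$-cell has either no face of the
above kind or exactly two. In the latter case the two faces are opposite, have
the same value under $\phi$, and occur with opposite signs.

Second, $\phi$ vanishes on $C^s_\ell$. A cube of the above kind is dual to a
face on which $y_i=d_i$ for all $i\in R'$. In case (i) this face lies in
$\{t=s\}$, so it does not occur in $C^s$. In case (ii), if the face meets
$\{t<s\}$, then $y_{\ell+1}<d_{\ell+1}$ on it by \eqref{eq:height}. So
$b'\in B^{\ell+1}_{d_{\ell+1}-1}$ and $\bar b'=0$.

Third, $\phi(z)\neq0$. Indeed $A\cap\At^i_k=A^i_k$, so $a_j$ lies in
$\At^i_{d_i-1}$ exactly when $j\neq i$. Therefore
\[
\phi(z)=\bigotimes_{i\in R'}\bigl([\xi_i]-[\xi_i+a_i]\bigr)\otimes\bar b ,
\]
which is a sum of $2^\ell$ distinct basis elements with coefficients
$\pm\bar b$.

Suppose that $\partial z=\partial w$ with $w\in C^s_\ell$. Then $z-w$ is a
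boundary in $C$, by Proposition \ref{prop:resolution}. The first two
properties give $\phi(z)=\phi(w)=0$, contradicting the third.
\end{proof}

\subsection{Proof of the main theorem}
If $(A,B)$ is $m$-tame, then $B$ is of type $\FP_m$ by Corollary
\ref{cor:sufficient}. If not, then $\ell\leq m$, and $B$ is not of type
$\FP_\ell$ by Lemma \ref{lem:dies} and Proposition \ref{prop:essential}. This
proves Theorem \ref{thm:main}(1).

For (2) take $B=\Z$, so that $\Delta(B)=\emptyset$. By Lemma
\ref{lem:coinvariants}, the pair $(A,\Z)$ is $m$-tame exactly when $A_K$ is.
Tameness implies type $\F_m$ by Corollary \ref{cor:sufficient}. Type $\F_m$
implies type $\FP_m$, which implies tameness by (1). \qed

\section{Abelian-by-polycyclic groups}

We now drop Assumption \ref{ass:setting}.

\begin{prop}\label{prop:nba}
Let $G$ be a finitely generated abelian-by-polycyclic group with $G'$
nilpotent, and let $m\geq1$. Then $G$ is of type $\F_m$ if and only if it is
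of type $\FP_m$, if and only if $G'/G''$ is $m$-tame over $G/G'$.
\end{prop}
\begin{proof}
Let $A$ be an abelian normal subgroup with polycyclic quotient. Replacing it
by $A\cap G'$, we may assume that $A\subset G'$. Then $K=G'/A$ acts
nilpotently on $A$. Choose $G_1\supset G'$ of finite index in $G$ such that
$Q=G_1/G'$ is free abelian. Theorem \ref{thm:main}(2) applies to $G_1$. In the
exact sequence of $\Z Q$-modules
\[
H_2(K;\Z)\to A_K\to G'/G''\to H_1(K;\Z),
\]
the outer terms are finitely generated abelian groups. Hence
$\Delta(A_K)=\Delta(G'/G'')$. Neither this cone nor the finiteness properties
change on passing between $G_1$ and $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Clearly (1) implies (2). By Theorem \ref{thm:GKR}, Proposition \ref{prop:nba}
and (F4), (2) implies (4) and (4) implies (1). Theorem \ref{thm:main}(2),
applied to the preimage of $H_0$, shows that (3) implies (1).

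Finally, assume (4), and hence (1). The group $A_0=A\cap G_0$ has finite index
in $A$. Let $H_1$ be a subgroup of finite index in the image of $G_0$ that
acts trivially on $A/A_0$, and put $K=H_1'$. Then $\aug_KA\subset A_0$.
Moreover, $K$ lies in the image of the nilpotent group $G_0'$, and
$[A_0,G_0']\subset G_0'$. So $K$ acts nilpotently on $A$. Choose
$H_0\supset K$ of finite index in $H_1$ with $H_0/K$ free abelian. The
preimage of $H_0$ in $G$ is of type $\F_m$, so $A_K$ is $m$-tame by Theorem
\ref{thm:main}(2). This is (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quotients}]
Condition (3) involves only the $\Z H$-module $A$, which proves the first
claim. For the second, let $\Gamma$ be the image of $G_0$ in a quotient of
$G$, with $G_0$ as in (4). Then $\Gamma'$ is nilpotent, and $\Gamma'/\Gamma''$
is a quotient of $G_0'/G_0''$. Pulling back characters therefore embeds
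$\Delta(\Gamma'/\Gamma'')$ in $\Delta(G_0'/G_0'')$, and the quotient satisfies
(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modules}]
Pass to the preimage of a free abelian subgroup of finite index in $Q$, and
apply Theorem \ref{thm:main}(1) with $K=1$.
\end{proof}

\begin{example}
Let $p_1,\dots,p_k$ be distinct primes, with $k\geq2$. Put
\[
\Lambda=\Z[1/(p_1\cdots p_k)],\qquad
Q_0=\Bigl\{\prod_i p_i^{n_i}:\sum_i n_i=0\Bigr\}\subset\Lambda^\times .
\]
Let $\Z^2\rtimes\Z\subset\mathrm{GL}_3(\Z)$ be the affine group generated by
the integer translations and a hyperbolic matrix. The group
$H=(\Z^2\rtimes\Z)\times Q_0$ acts on $A=\Lambda^3$, with $Q_0$ acting by
scalars, and $G=A\rtimes H$ is not virtually metabelian.

The translation subgroup $K=\Z^2$ acts nilpotently, and $A_K=\Lambda$. The
cone $\Delta(A_K)$ consists of the $k$ rays spanned by the $p_i$-adic
valuations of $Q_0$. Up to scale, the only linear dependence among these
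valuations is that their sum is zero. So $G$ is of type $\F_{k-1}$ and not of
type $\FP_k$. The same holds for every other extension with this kernel,
quotient and action.
\end{example}

\end{document}
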